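# Algebraicity of some exceptional loci over number fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an open image theorem over bases of arbitrary dimension for a class of families with an automorphism of large prime order. Among the points of bounded degree, those with small Galois image are exactly the points of a proper Zariski closed subset. In particular, for a prime $d\ge 23$, the Noether–Lefschetz theorem for the surfaces $x_3^d=f(x_0,x_1,x_2)$ over a given number field holds with "general" in place of "very general". The proof uses the logarithmic Frobenius at the boundary and the Ax–Schanuel theorem.

## §0. Introduction

We begin by defining the exceptional locus for the families to be treated.

Fix an odd prime $d$, and put $A=(\mathbf Z/d)^\times$ and $B=A/\{\pm1\}$. Let $S$ be a smooth connected variety of dimension $n\ge1$ over $\mathbf Q$. It need not be geometrically connected, so varieties over number fields are included. Let $X\to S$ be smooth and projective with geometrically connected fibers, and let the group scheme $\mu_d$ act on $X$ over $S$.

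Fix an invariant relatively ample class and an integer $w\ge1$. Let $V$ be the complement of the $\mu_d$-invariants in the primitive cohomology of degree $w$ of the fibers. Its de Rham and complex Betti realizations split into eigenspaces $V_a$ ($a\in A$) of a common rank $b$. The polarization makes $V_{-a}$ dual to $V_a$. Put $h^i_a=\operatorname{rank}\operatorname{gr}^i_FV_a$.

Let $\hat G$ be the group of $\mu_d$-equivariant similitudes of $V$, and let $G$ be its derived group. Over $\mathbf C$, the Lie algebra of $G$ is $\mathfrak g=\bigoplus_{\beta\in B}\mathfrak g_\beta$, where $\mathfrak g_{\pm a}\simeq\mathfrak{sl}(V_a)$. By the *monodromy group* we mean the identity component of the Zariski closure of the monodromy.

A closed point $s\in S$ is *exceptional* if the image of $\operatorname{Gal}(\overline{\mathbf Q}/\mathbf Q(s))$ on the $\ell$-adic fiber of $V$ contains no open subgroup of $G(\mathbf Q_\ell)$. This does not depend on $\ell$ (5.1). For example, $s$ is exceptional if an algebraic class on some power $X_s^k$ has a component in $V_s^{\otimes k}$ which is not fixed by $G$.

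Consider the following conditions.

(H1) $b\ge3$, and the monodromy group of $V$ is $G$.

(H2) $V$ has infinite monodromy on every curve in $S_{\mathbf C}$.

(H3) There is $a_0\in A$ such that, for $a\ne a_0$, the sequence $(h^i_a)_i$ is not a shift of $(h^i_{a_0})_i$.

(H4) $\displaystyle \sum_{a\in A}\Bigl(1-\frac{\max_ih^i_a}{b}\Bigr)\ \ge\ 12w^2(w+1)\Bigl(1+\frac{2n}{b-1}\Bigr)$.

**Theorem 0.1.** *Assume* (H1)–(H4). *Let $D\ge1$, and let $Z$ be the Zariski closure of the set of exceptional points of degree at most $D$. Then $Z\neq S$, and every closed point of $Z$ is exceptional.*

*More generally, let $p$ be a sufficiently large prime which generates $A$, and let $e\ge1$. The same conclusions hold for the closure of the set of exceptional points $s$ such that all primes of $\mathbf Q(s)$ over $p$ have ramification index at most $e$.*

Let $\mathcal F_{r,d}$ be the space of nonsingular forms $f(x_0,\dots,x_r)$ of degree $d$. Let $X_f\subset\mathbf P^{r+1}$ be the hypersurface $x_{r+1}^d=f$, and take $V=H^r_{\rm prim}(X_f)$. Theorem 0.1 gives the following.

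**Theorem 0.2.** *Let $r\ge1$, and let the prime $d$ be sufficiently large in terms of $r$. For every $D$, there is a Zariski closed subset $Z_D\subsetneq\mathcal F_{r,d}$ such that a form $f$ over a number field of degree at most $D$ is exceptional if and only if $f\in Z_D$.*

For divisor classes the bound on $d$ is explicit, and one prime over $p$ is enough.

**Theorem 0.3.** *Let $d\ge23$ be a prime. Let $p$ be a sufficiently large prime which generates $A$, and let $e\ge1$. Consider the forms $f\in\mathcal F_{2,d}(\overline{\mathbf Q})$ defined over a number field having at least one prime over $p$ with ramification index at most $e$. Those for which $X_f$ has geometric Picard number greater than $1$ are not Zariski dense.*

*In particular, this non-density holds over all number fields of bounded degree, and over all number fields of bounded root discriminant.*

No good reduction hypothesis and no bound on heights is imposed.

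**Remark 1.** The locus defined by one Hodge theoretic condition is algebraic. This is proved in [CDK95] for a Hodge class, in [BP13] for the vanishing of a normal function, and by Kato–Nakayama–Usui [KNU11] for the coincidence of mixed period maps. Our starting point was the question whether the union of such loci over all conditions is still algebraic. The Zilber–Pink conjecture predicts that it is, when the conditions are atypical. Baldi–Klingler–Ullmo [BKU24] treat the components of positive period dimension, which leaves the isolated points.

On the arithmetic side, the exceptional rational points form a thin set ([Se89] 10.6). When $S$ is a curve, Cadoret–Tamagawa [CT13] prove that those of bounded degree are finite in number. In higher dimension, non-density has been deduced in some cases from the Bombieri–Lang conjecture; see [Va22] for K3 surfaces. The density of algebraic Hodge generic points is proved in [BBU26]. An announcement by Alpöge of the Zilber–Pink conjecture for mixed Shimura varieties is reported in arXiv:2612.22379. It would give the consequence of 0.2 for algebraic cycles when $r=1$. For $r\ge2$, the variations in 0.2 and 0.3 are not of Shimura type.

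**Remark 2.** Frobenius permutes the $V_a$ cyclically. Hence a Frobenius-stable structure on $V$ has only as many parameters as one of its components, whereas the Hodge conditions on the components add up.

The idea of comparing a semilinear Frobenius with the period map is due to Lawrence–Venkatesh [LV20]. So are the use of purity in 6.2 and the use of Ax–Schanuel to obtain non-density (see also [Ha21]). Studying a point together with its Frobenius conjugates goes back to Buium [Bu96] and Hrushovski [Hr01]. Dogra–Saha [DS26] apply that idea to the unramified Zilber–Pink conjecture for abelian varieties.

**Remark 3.** We do not prove the full Zilber–Pink conjecture for these families. We do not control points of unbounded ramification, or Hodge tensors not known to be Galois invariant. The set $Z$ is not effective.

§1 is preparatory. In §2–§3 we state three theorems, the last of which is a criterion for non-density. They are proved in §4. We apply the criterion to Theorem 0.1 in §5–§6, and to hypersurfaces in §7.

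## §1. Frobenius near the boundary

**1.1.** Let $p\ne d$ be a prime and put $C=\mathbf C_p$. Fix an isomorphism of fields $C\simeq\mathbf C$, and the branch of the $p$-adic logarithm with $\log p=0$. Fix a lift $\tau\in\operatorname{Gal}(\overline{\mathbf Q}_p/\mathbf Q_p)$ of $x\mapsto x^p$, and extend it to $C$. The *ramification* of $s\in S(\overline{\mathbf Q}_p)$ is the ramification index of $\mathbf Q_p(s)$.

For such $s$, let $V_s$ denote the de Rham fiber. Conjugation gives a $\tau$-semilinear bijection $\tau_*:V_s\to V_{\tau s}$. It preserves $F$ and each $V_a$, because these are defined over $\mathbf Q$.

By $p$-adic Hodge theory, $V_s=\mathbf D_s\otimes_{\mathbf Q_p^{\rm ur}}\overline{\mathbf Q}_p$, where $\mathbf D_s$ is $D_{\rm pst}$ of the $p$-adic fiber. Let $\varphi$ be the Frobenius of $\mathbf D_s$, and put $\Theta_s=\varphi\otimes\tau$. This is a $\tau$-semilinear similitude with the following properties.

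(1) $\Theta_sV_{a,s}=V_{pa,s}$. Indeed, $\Theta_s$ commutes with the action of each $\zeta\in\mu_d$, and $\tau\zeta=\zeta^p$. Hence $\Theta_s$, acting by conjugation, carries $\mathfrak g_{\beta,s}$ to $\mathfrak g_{p\beta,s}$.

(2) $\tau_*\Theta_s=\Theta_{\tau s}\tau_*$.

(3) If a subspace of a tensor space of the $p$-adic fiber is stable under an open subgroup of the Galois group, then its de Rham realization is $\Theta_s$-stable.

(4) If $v\in V_s$ is the class of an algebraic cycle, then $v\in F^{w/2}$ and $\Theta_sv=p^{w/2}v$.

**1.2.** We call $S$ a *semistable base* if the following data exist.

- A smooth projective variety $\bar S$ with a strict normal crossing divisor $\Delta$, such that $S$ is a dense open subset of $\bar S-\Delta$.
- A weakly semistable morphism $\bar X\to(\bar S,\Delta)$ in the sense of [AK00].
- An $S$-morphism $\bar X|_S\to X$ which is birational on every fiber.

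We do not require $\mu_d$ to act on $\bar X$. By [AK00] Theorem 0.3, such data exist after altering and shrinking the base. So, by Noetherian induction, any $S$ is covered by finitely many quasi-finite morphisms from semistable bases.

In the rest of §1, let $S$ be a semistable base. Then $\bar X\to\bar S$ is log smooth, vertical and saturated. Its relative log de Rham cohomology sheaves are locally free, with nilpotent residues ([IKN05]). Let $H$ be the one of degree $w$. Pull-back makes $V$ a horizontal subbundle of $H|_S$.

We call $p\neq d$ *good* if $\bar X\to(\bar S,\Delta)$ extends over $\mathbf Z_p$ with all these properties. All large $p$ are good. The reduction is then of Cartier type ([Ts19]).

**1.3.** Let $p$ be good. A *chart* is an affine open $\operatorname{Spf}R$ of the $p$-adic completion of $\bar S$ on which $H$ is free, with étale coordinates $x_1,\dots,x_n$ such that $\Delta=\{x_1\cdots x_k=0\}$. Let $U$ be the associated affinoid over $C$, and put $\Delta_0=\{x_1=\dots=x_k=0\}\subset U$. There are finitely many charts such that every point of $\bar S(C)$ lies in a residue disc meeting $\Delta_0$ for one of them.

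Let $\sigma:U\to U$ be induced by the Frobenius lift $x_i\mapsto x_i^p$ of $R$. The points $\sigma s$ and $\tau s$ lie in the same residue disc. The log crystalline Frobenius gives a horizontal isomorphism $\Phi:\sigma^*H\to H$ on $U$ ([HK94] 2.24).

Let $N_1,\dots,N_k$ be the residues of $H$ on $\Delta_0$. They commute, and they are horizontal for the induced connection $\nabla_0$ on $H|_{\Delta_0}$.

Let $\mathbf B$ be the closed $n$-dimensional polydisc of a radius $\rho<1$. Define $\varepsilon:\Delta_0\times\mathbf B\to U$ by letting $\varepsilon(z,y)$ be the point of the residue disc of $z$ with coordinates $x(z)+y$. The next lemma is a standard form of Dwork's argument.

**Lemma 1.4.** *There is a unique analytic isomorphism $P(z,y):H_z\to H_{\varepsilon(z,y)}$ on $\Delta_0\times\mathbf B$ with $P(z,0)=1$ which transforms $\nabla_0+\sum_{i\le k}N_i\,dy_i/y_i$ into $\varepsilon^*\nabla$. It satisfies*
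$$P(z,y)\,\Phi(z)=\Phi(\varepsilon(z,y))\,P(\sigma z,y^\sigma),\qquad y^\sigma:=(x(z)+y)^p-x(z)^p .$$

*Proof.* Put $N_i=0$ for $i>k$. The equations in the $y$-directions determine the Taylor coefficients $P_\nu(z)$ recursively. At each step we invert an operator $\nu_i+\operatorname{ad}N_i$ with $\nu_i>0$. By integrability, and the invertibility of the same operators, the $z$-part of the transformed connection does not depend on $y$. Hence it is $\nabla_0$.

The connection is integral and the $N_i$ are nilpotent, so $|P_\nu|\le|\nu!|^{-2\operatorname{rank}H}$. Thus $P$ converges and is invertible for small $\rho$. The displayed identity follows from uniqueness. Since $|y^\sigma|\le\max(|p||y|,|y|^p)$, iterating this identity extends $P$ to every $\rho<1$. ∎

**Proposition 1.5.** *Let $s\in S(\overline{\mathbf Q}_p)\cap U$, and suppose that $\tau s=\varepsilon(z,y)$ and $\sigma s=\varepsilon(z,y')$. Then $\Theta_s\tau_*^{-1}:V_{\tau s}\to V_s$ is the restriction of*
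$$\Phi(s)\,P(z,y')\,\exp\Bigl(\sum_{i\le k}\log(y_i/y_i')\,N_i(z)\Bigr)P(z,y)^{-1}.$$

*Proof.* The horizontal sections of $H$ on the residue disc, with the $\log x_i$ ($i\le k$) allowed as coefficients, are
$$P(z,y)\exp\Bigl(-\sum N_i(z)\log y_i\Bigr)v\qquad(v\in H_z).$$
The product of the last three factors in the statement is the parallel transport from $\tau s$ to $\sigma s$ defined by these sections. So it does not depend on $z$.

Let $o$ be the point with Teichmüller coordinates in the residue disc of $s$. Then $o\in\Delta_0$ and $\sigma o=\tau o$. Let $T_s:H_o\to H_s$ be the evaluation at $s$ of the above sections with center $o$. Define $T_{\tau s}$ and $T_{\sigma s}$ in the same way, with center $\sigma o$.

Let $K=\mathbf Q_p(s)$, let $\varpi$ be a uniformizer, and let $W$ be the Witt ring of the residue field. Lift $s$ along $u\mapsto\varpi$ to $\tilde s:R\to W[[u]]$ with $\tilde s(0)=o$. We can arrange that $\tilde s(x_i)=u^{m_i}c_i(u)$ for $i\le k$, where $c_i(0)$ is a Teichmüller unit.

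By base change for log crystalline cohomology ([Ka89] §6), $\tilde s^*H$ computes the cohomology of $\bar X_s$ over the divided power envelope of $W[u]\to O_K$. Hence the Hyodo–Kato cohomology is $H_o$, with Frobenius $\Phi(o)\tau_*$. Its unique Frobenius-equivariant lifting to $\tilde s^*H$ is
$$(\tilde s^*P)\exp\Bigl(-\sum N_i\log c_i(u)\Bigr),$$
by 1.4. The Hyodo–Kato isomorphism for $\varpi$ is the value of this lifting at $u=\varpi$ ([HK94] §5). Passing to the branch $\log p=0$ multiplies it by $\exp(-\log\varpi\sum m_iN_i)$. The result is $T_s$.

For proper, log smooth, vertical, fine and saturated schemes over $O_K$ with reduction of Cartier type, the semistable comparison theorem identifies these data with $D_{\rm st}$ of étale cohomology and its embedding in de Rham cohomology ([Ni08], [Ni09]). Therefore
$$\Theta_sT_s=T_s\Phi(o)\tau_*=\Phi(s)T_{\sigma s}\tau_*=\Phi(s)T_{\sigma s}T_{\tau s}^{-1}\tau_*T_s$$
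on $H$. We restrict to $V$ by the functoriality of $\Theta_s$. ∎

## §2. Frobenius conjugates of a generic point

In §2–§4, we assume (H2), (H3), that $b\geq 3$, and that $p$ generates $A$.

**2.1.** An irreducible subvariety of $S_C$ is *full* if the monodromy group of $V$ on its smooth locus is $G$.

Monodromy groups of polarizable integral variations are semisimple ([D71] 4.2.9), and they are unchanged by dominant base change. By regularity of the connection, they are the identity components of the differential Galois groups. So they are also compatible with conjugation by automorphisms of $C$.

**2.2.** Let $\Sigma\subset S(\overline{\mathbf Q}_p)$ be a set whose Zariski closure $Y_0\subset S_C$ is irreducible and full. Choose an ultrafilter on $\Sigma$ which contains the trace of every dense open subset of $Y_0$. The words *almost all* refer to this ultrafilter.

For a map $g$ from $\Sigma$ to a Noetherian space, let $\lim g$ be the smallest closed set containing $g(s)$ for almost all $s$. It is irreducible, and each of its dense open subsets contains almost all $g(s)$.

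Put $s_j=\tau^js$ for $j\in\mathbf Z$. Then $\lim s_j=\tau^jY_0$ is full. Write $i\approx j$ if, on $\lim(s_i,s_j)\subset S_C^2$, the sum of the two pull-backs of $V$ has monodromy group different from $G\times G$. For $J\ge1$, put
$$Y=\lim(s_0,\dots,s_{J-1})\subset S_C^J .$$
Choose a representative $a(\beta)\in A$ of each $\beta\in B$. Let $V_{j,\beta}$ be the pull-back of $V_{a(\beta)}$ to $Y$ by the $j$-th projection.

**Theorem 2.3.** (i) *The relation $\approx$ is congruence modulo some $\kappa\in\{1,2,\dots,\infty\}$, where $\kappa=\infty$ means equality.*

(ii) *$\dim Y\le n\min(\kappa,J)$.*

(iii) *Let $\Pi$ be a set of pairs $(j,\beta)$ with $0\le j<J$, no two of which have the same $\beta$ and equivalent $j$. Then the monodromy of $(V_{j,\beta})_{(j,\beta)\in\Pi}$ is Zariski dense in $\operatorname{PGL}_b^\Pi$.*

**2.4.** A *Frobenius system* at $s$ is a family of subspaces $\mathfrak m_\beta\subset\mathfrak g_{\beta,s}$ ($\beta\in B$) such that $\Theta_s\mathfrak m_\beta=\mathfrak m_{p\beta}$.

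Suppose that $S$ is a semistable base, that $p$ is good, and that the points of $\Sigma$ have ramification at most $e$. Suppose also that a Frobenius system $(\mathfrak m_\beta(s))$, of dimension independent of $s$, is given at each $s\in\Sigma$. Let $\tilde Y$ be the limit of $(s_j,\tau_*^j\mathfrak m_\beta(s))_{0\le j<J,\,\beta\in B}$ in the corresponding product of Grassmann bundles over $S_C^J$. It dominates $Y$.

**Theorem 2.5.** *Let $Y^\circ\subset Y$ be a dense open subset. There are a formal power series ring $O$ over $C$ in finitely many variables, with fraction field $\mathcal K$, and a point $\xi=(\xi_j,\mathfrak m_{j,\beta})\in\tilde Y(O)$ with the following properties.*

(i) *The generic point of $\operatorname{Spec}O$ maps to the generic point of $\tilde Y$, and the closed point lies over $Y^\circ$.*

(ii) *There are a field $C\subset L_0\subset\mathcal K$ with $\operatorname{trdeg}_CL_0\le\dim Y$, and isomorphisms $\Psi_j:\xi_{j+1}^*V\to\xi_j^*V$ over $\mathcal K$ for $0\le j<J-1$. They carry $\mathfrak m_{j+1,\beta}$ to $\mathfrak m_{j,p\beta}$, and their matrices in horizontal bases have entries in $L_0$.*

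These two theorems are proved in 4.2 and 4.3.

## §3. A criterion for non-density

**3.1.** Let $M$ be a constructible subset of a Grassmannian of subspaces of $\mathfrak{sl}_b$, defined over $\mathbf Q$ and stable under $\operatorname{Aut}(\mathfrak{sl}_b)$. Let $\mathrm{Fl}_\beta$ be the variety of flags in $C^b$ of the type of the Hodge filtration of $V_{a(\beta)}$.

For each $\beta\in B$, let $I_\beta\subset M\times\mathrm{Fl}_\beta$ be a $\operatorname{PGL}_b$-stable constructible subset defined over $\mathbf Q$. Assume that each fiber of $I_\beta\to M$ has codimension at least $c_\beta$ in $\mathrm{Fl}_\beta$.

A Frobenius system at $s$ is *of type $I$* if $(\mathfrak m_\beta,F)\in I_\beta$ for all $\beta$, in any basis of $V_{a(\beta),s}$.

**Theorem 3.2.** *Let $p$ be sufficiently large, in terms of $X\to S$ only, and let $e\geq 1$. Assume*
$$\sum_{\beta\in B}c_\beta\ \ge\ 2n+\dim M .$$
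*Let $\Sigma\subset S(\overline{\mathbf Q}_p)$ be a set of points of ramification at most $e$, each of which has a Frobenius system of type $I$. Then no irreducible component of the Zariski closure of $\Sigma$ in $S_C$ is full.*

## §4. Proofs of Theorems 2.3, 2.5 and 3.2

**Lemma 4.1.** *Let $g_1,g_2$ be morphisms from a smooth irreducible complex variety to $S_{\mathbf C}$. Suppose that $g_1^*V_a$ and $g_2^*V_{a'}$ are isomorphic irreducible local systems. Then $a=a'$ and $g_1^*V_{\mathbf C}\simeq g_2^*V_{\mathbf C}$.*

*Proof.* Applying automorphisms of $\mathbf C$ to the coefficients, we get $g_1^*V_{ca}\simeq g_2^*V_{ca'}$ for all $c\in A$. An irreducible local system underlies at most one polarizable complex variation of Hodge structure, up to shift ([D87] 1.13). Take $c$ with $ca=a_0$. Then (H3) gives $a=a'$. Summing over $c$ gives the second assertion. ∎

**4.2.** *Proof of Theorem 2.3.* Let $\mathfrak n$ be the Lie algebra of the monodromy group of the sum of the $J$ pull-backs of $V$ to $Y$. It is semisimple, and it surjects onto each of the $J$ copies of $\mathfrak g$. So exactly one simple ideal $\mathfrak n_{j,\beta}$ acts nontrivially on $V_{j,\beta}$. For fixed $j$, these ideals are distinct.

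Suppose that $\mathfrak n_{i,\beta}=\mathfrak n_{j,\beta'}$. A nontrivial $b$-dimensional representation of $\mathfrak{sl}_b$ is the standard one or its dual. Hence, on a finite étale cover of the smooth locus of $Y$, the local system $V_{i,\beta}$ is isomorphic to $V_{j,\beta'}$ or to its dual. By 4.1, we have $\beta=\beta'$, and the $i$-th and $j$-th pull-backs of every $V_a$ are isomorphic on this cover.

It follows that $\mathfrak n_{i,\beta}=\mathfrak n_{j,\beta'}$ if and only if $i\approx j$ and $\beta=\beta'$. This proves (iii).

The same argument applies to any finite set of indices, so $\approx$ is an equivalence relation. Since $\tau$ carries $\lim(s_i,s_j)$ to $\lim(s_{i+1},s_{j+1})$, the relation is invariant under translation by 2.1. This proves (i).

For (ii), it suffices to show that $\lim(s_i,s_j)\to\lim s_i$ is generically finite when $i\approx j$. Take a finite étale cover of the smooth locus of $\lim(s_i,s_j)$ on which the two pull-backs of $V_{\mathbf C}$ are isomorphic. If the claim fails, this cover contains a curve contracted by the first projection and not by the second. Then $V$ has finite monodromy on its image under the second projection. This contradicts (H2). ∎

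**4.3.** *Proof of Theorem 2.5.* We discard negligible subsets of $\Sigma$ without comment. So we may assume that all $s$ lie in residue discs meeting $\Delta_0$ for one chart. Charts are defined over $\mathbf Z_p$, so the same holds for all $s_j$.

*Step 1. Bounded coordinates.* The points $s_0,\dots,s_{J-1}$ are defined over a field of ramification index at most $e^J$. Take $\rho=|p|^{1/e^J}$. For $j<J-1$, we can write
$$s_{j+1}=\varepsilon(z_j,y_j),\qquad \sigma s_j=\varepsilon(z_j,y'_j),\qquad z_j\in\Delta_0,\quad y_j,y_j'\in\mathbf B. \tag{1}$$
For $i\le k$, we have $y_{ji}=\tau(x_i(s_j))$ and $y'_{ji}=x_i(s_j)^p$, and both are nonzero. Put $t_{ji}=\log(y_{ji}/y'_{ji})$. Because the ramification is bounded, the $t_{ji}$ lie in a fixed closed disc.

*Step 2. Relations among the logarithms.* For an integer vector $\nu=(\nu_{ji})_{j<J-1,\,i\le k}$, put $x^\nu=\prod x_i(s_j)^{\nu_{ji}}$. Let $\Lambda$ be the group of $\nu$ such that the valuation of $x^\nu$ is bounded on almost all of $\Sigma$.

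The corank of $\Lambda$ is at most $\dim Y$. Indeed, take vectors which are independent modulo $\Lambda$, and a nonzero polynomial over $C$ in the corresponding $x^\nu$. For almost all $s$, its terms have pairwise different valuations, so it does not vanish. Hence these $x^\nu$ are algebraically independent on $Y$.

For $\nu\in\Lambda$, the valuation of $x^\nu$ is bounded and has bounded denominator. So it equals a constant $m_\nu$ for almost all $s$; here $p$ has valuation $1$. Let $\nu$ run over a basis of a subgroup of finite index of $\Lambda$ on which $m_\nu\in\mathbf Z$. Since $p^{-m_\nu}x^\nu$ is a unit, the element
$$q_\nu=\tau(p^{-m_\nu}x^\nu)\big/(p^{-m_\nu}x^\nu)^p$$
satisfies $|q_\nu-1|\le\rho$. Moreover,
$$q_\nu=p^{(p-1)m_\nu}\prod(y_{ji}/y'_{ji})^{\nu_{ji}},\qquad \log q_\nu=\sum\nu_{ji}t_{ji}. \tag{2}$$

*Step 3. An affinoid limit.* Cover a projective compactification of $\tilde Y$ by finitely many affinoids, and keep one containing almost all of our points. Record together the point of this affinoid and the quantities $s_j,z_j,y_j,y_j',t_{ji},q_\nu$. This gives a map from $\Sigma$ to a single affinoid over $C$.

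Let $T$ be its limit for the Zariski topology of that affinoid, with the reduced structure. Then $\mathcal O(T)$ is a domain whose fraction field contains $C(\tilde Y)$. A meromorphic function on $T$ which vanishes at almost all of our points is zero.

In particular, (1) and (2) hold on $T$, where $\log q_\nu$ is given by its convergent series. On $T$, define
$$\Psi_j=\Phi(s_j)\,P(z_j,y_j')\exp\Bigl(\sum_it_{ji}N_i(z_j)\Bigr)P(z_j,y_j)^{-1}.$$
By 1.5, its restriction to $V$ at each of our points is $\Theta_{s_j}\tau_*^{-1}$. By 1.1 (2), this map carries $\tau_*^{j+1}\mathfrak m_\beta(s)$ to $\tau_*^j\mathfrak m_{p\beta}(s)$. So, over the fraction field of $\mathcal O(T)$, the map $\Psi_j$ preserves $V$ and carries $\mathfrak m_{j+1,\beta}$ to $\mathfrak m_{j,p\beta}$.

Choose a smooth point of $T$ which maps into $\tilde Y$, lies over $Y^\circ$, and at which no $y_{ji}$ or $y'_{ji}$ ($i\le k$) vanishes. Let $O$ be the completed local ring there. Since $\mathcal O(T)\to O$ is injective, (i) holds.

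*Step 4. The field $L_0$.* Choose $\lambda_{ji}\in O$ with $d\lambda_{ji}=d\log(y_{ji}/y'_{ji})$. Put $\omega_{ji}=t_{ji}-\lambda_{ji}$, and let $L_0$ be the field generated over $C$ by the $\omega_{ji}$. By (2), the sum $\sum\nu_{ji}\omega_{ji}$ is constant for every $\nu\in\Lambda$. Hence $\operatorname{trdeg}_CL_0\le\dim Y$.

If we replace $t_{ji}$ by $\lambda_{ji}$ in the formula for $\Psi_j$, we get a horizontal isomorphism $\Psi_j^0$, by 1.4. The nilpotent endomorphisms $\tilde N_{ji}=P(z_j,y_j)N_i(z_j)P(z_j,y_j)^{-1}$ are horizontal too, and
$$\Psi_j=\Psi_j^0\exp\Bigl(\sum_i\omega_{ji}\tilde N_{ji}\Bigr).$$
So the matrix of $\Psi_j$ in horizontal bases of $H$ has entries in $L_0$. Since $V$ is a horizontal subbundle, (ii) follows. ∎

**4.4.** We use the Ax–Schanuel theorem in the following form ([BCFN21] Theorem A).

*Let $\mathcal P\to Y^\circ$ be a flat algebraic principal bundle over a smooth irreducible complex variety. Suppose that its group $\mathcal G$ is semisimple and its monodromy is Zariski dense. Let $\mathcal W\subset\mathcal P$ be an irreducible algebraic subvariety, and let $\mathcal V$ be an irreducible analytic germ contained in $\mathcal W$ and in a horizontal leaf. If $\mathcal V$ has Zariski dense image in $Y^\circ$, then $\dim\mathcal W\ge\dim\mathcal V+\dim\mathcal G$.*

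Suppose that $\dim Y^\circ>0$, and let $\hat\xi\in\mathcal P(O)$ be horizontal with Zariski dense image in $Y^\circ$. Let $\mathcal W$ be its Zariski closure. Then $\hat\xi$ factors through the completion of an irreducible germ $\mathcal V$ of the intersection of $\mathcal W$ with a leaf. This germ has dense image in $Y^\circ$, and hence positive dimension. Therefore
$$\operatorname{trdeg}_CC(\hat\xi)>\dim\mathcal G. \tag{3}$$

**4.5.** *Proof of Theorem 3.2.* Cover $S$ by finitely many semistable bases as in 1.2, and take $p$ good for all of them. They have dimension at most $n$ and inherit (H2) and (H3). Points lift to them over extensions of bounded degree. So, if the theorem fails, we may enlarge $e$ and shrink $\Sigma$ to reach the situation of 2.2 and 2.4.

Put $\delta=|B|$ and $\kappa'=\min(\kappa,\delta)$. Identify $B$ with $\mathbf Z/\delta$ so that multiplication by $p$ becomes addition of $1$. A *chain* is a set $\{(j,\gamma-j)\mid0\le j<J\}$ with $\gamma\in\mathbf Z/\delta$. We choose $J$ and $\Pi$ as follows.

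*Case* 1: $\kappa\ge\delta$. Take $J=\delta$, and let $\Pi$ be the union of all $\delta$ chains.

*Case* 2: $\kappa<\delta$. Take $J=\operatorname{lcm}(\kappa,\delta)$, and let $\Pi$ be the union of the chains with $0\le\gamma<\gcd(\kappa,\delta)$. The map $\Pi\to\mathbf Z/\kappa\times\mathbf Z/\delta$ is injective. Indeed, the image of $(j,\gamma-j)$ determines $\gamma$ modulo $\gcd(\kappa,\delta)$, and then $j$ modulo $J$. By counting, the map is bijective.

In both cases $\Pi$ satisfies the hypothesis of 2.3 (iii), it is a union of at most $\kappa'$ chains, and each $\beta$ occurs in it exactly $\kappa'$ times. Also $\dim Y\le\kappa'n$ by 2.3 (ii).

Let $Y^\circ$ be the smooth locus of $Y$. Let $\mathcal P$ be the bundle of projective frames of $(V_{j,\beta})_{(j,\beta)\in\Pi}$, with group $\mathcal G=\operatorname{PGL}_b^\Pi$. Take $\xi$ as in 2.5. Horizontal bases of the $\xi_j^*V_a$ give a horizontal point $\hat\xi\in\mathcal P(O)$, to which (3) applies.

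Let $\bar{\mathfrak m}_{j,\beta}\in M(\mathcal K)$ be $\mathfrak m_{j,\beta}$ written in the horizontal basis. Let $L\subset\mathcal K$ be generated by $C(Y)$, by $L_0$, and by the $\bar{\mathfrak m}_{j,\beta}$ for $(j,\beta)\in\Pi$. By 2.5 (ii), all $\bar{\mathfrak m}_{j,\beta}$ in one chain are defined over the field generated by $L_0$ and any one of them. Hence
$$\operatorname{trdeg}_CL\le2\dim Y+\kappa'\dim M\le\kappa'(2n+\dim M).$$

Choose a basis of $V_{j,\beta}$ over $C(Y)$. In it, the Hodge flag $F$ is defined over $L$, and the horizontal frame is an element $g_{j,\beta}\in\operatorname{PGL}_b(\mathcal K)$. The condition of being of type $I$ is constructible and is preserved by $\tau_*$. So it holds at the generic point of $\tilde Y$, that is,
$$(\bar{\mathfrak m}_{j,\beta},\,g_{j,\beta}^{-1}F)\in I_\beta .$$
Thus $g_{j,\beta}$ lies in a subvariety of $\operatorname{PGL}_b$ which is defined over $L$ and has codimension at least $c_\beta$. Therefore
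$$\operatorname{trdeg}_CC(\hat\xi)\le\dim\mathcal G+\kappa'\Bigl(2n+\dim M-\sum_\beta c_\beta\Bigr)\le\dim\mathcal G .$$
This contradicts (3). ∎

## §5. Preliminaries for the proof of Theorem 0.1

**5.1.** We check that being exceptional does not depend on $\ell$. The derived algebra of a linear Lie algebra equals that of its algebraic hull. So the Galois image contains an open subgroup of $G(\mathbf Q_\ell)$ if and only if its Zariski closure contains $G$.

A product of groups $\operatorname{SL}_b$ has no proper connected semisimple subgroup of full rank. Hence this condition says that the Zariski closure of the semisimplified representation has semisimple rank $|B|(b-1)$. The $\ell$-adic fibers form a compatible system ([KM74]). In a semisimple compatible system, this rank is independent of $\ell$ ([Hu13] Theorem 3.19).

**5.2.** In what follows, a *reductive subalgebra* means the Lie algebra of a reductive subgroup. For $m>0$, let $M_m$ be the set of self-normalizing subalgebras of $\mathfrak{sl}_b$ of codimension $m$ which are parabolic or reductive. If it is nonempty, then $m\ge b-1$.

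There are finitely many conjugacy classes of parabolic subalgebras and of semisimple subalgebras. A self-normalizing reductive subalgebra is the sum of its derived algebra and a Cartan subalgebra of the centralizer of that derived algebra. Hence $M_m$ is a finite union of orbits, each of dimension $m$.

Say that $\mu\in\mathfrak{sl}_b$ *splits* a flag $F$ if it is the traceless part of the grading operator of a splitting of $F$. For $c\ge0$, let $I_\beta(m,c)$ be the set of $(\mathfrak h,F)\in M_m\times\mathrm{Fl}_\beta$ such that $F$ is split by some $\mu\in\mathfrak h$ with exactly $c$ negative eigenvalues on $\mathfrak{sl}_b/\mathfrak h$. Eigenvalues are counted with multiplicity.

The eigenvalues of $\mu$ on $C^b$ are prescribed, so a maximal toral subalgebra of $\mathfrak h$ contains only finitely many such $\mu$. Hence the fiber of $I_\beta(m,c)$ over $\mathfrak h$ is a finite union of orbits of the connected group with Lie algebra $\mathfrak h$. Each orbit has codimension
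$$\dim\mathfrak{sl}_b/(\mathfrak h+F^0\mathfrak{sl}_b)=c.$$
So these sets are as in 3.1.

**Lemma 5.3.** *Let $\dim W=b\ge3$, and let $\mathfrak h\subset\mathfrak{sl}(W)$ be parabolic or reductive of codimension $m>0$. Let $\mu\in\mathfrak h$ be diagonalizable, with eigenvalues differing by integers of absolute value at most $w$. Write its largest multiplicity as $(1-\eta)b$. Then $\mu$ has at least $\eta m/(6w^2)$ nonzero eigenvalues on $\mathfrak{sl}(W)/\mathfrak h$.*

*Proof.* Put $\mathfrak s=\mathfrak{sl}(W)$. If $\mathfrak h$ is parabolic, choose a Levi subalgebra $\mathfrak l$ containing $\mu$. Then $\mathfrak s/\mathfrak l$ is the sum of $\mathfrak s/\mathfrak h$ and its dual. So we may assume that $\mathfrak h$ is reductive.

Write $Q(E)$ for the trace of $\mu^2$ on a module $E$. There are at least $\eta b^2$ nonzero eigenvalues on $\mathfrak s$, so $2b\,Q(W)=Q(\mathfrak s)\ge\eta b^2$. The eigenvalues on $\mathfrak s$ have absolute value at most $w$. Hence it suffices to prove
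$$Q(\mathfrak s/\mathfrak h)\ge\frac{m}{3b}\,Q(W). \tag{1}$$

Let $\mathfrak k$ be a simple ideal of $\mathfrak h$. Its Killing form is $2h^\vee/\iota$ times the trace form of $W$, where $h^\vee$ is the dual Coxeter number and $\iota\ge1$ is the Dynkin index of $W$ ([Dy52]). We claim that $2h^\vee/\iota\le b+2$, with one exception.

- For $\mathfrak{sp}_{2k}$, we have $h^\vee=k+1$ and $2k\le b$.
- For $\mathfrak{so}_k$ with $k\ge7$, we have $h^\vee=k-2$, $\iota\ge2$ and $k\le b$.
- For the five exceptional types, $2h^\vee=8,18,24,36,60$, while $b\ge7,26,27,56,248$ respectively.
- For $\mathfrak{sl}_k$, we have $h^\vee=k\le b$. The inequality can fail only if $\iota=1$ and $2k>b+2$.

Suppose first that the exception does not occur. The components of $\mu$ in the center and in the simple ideals of $\mathfrak h$ have rational eigenvalues on $W$, and they are orthogonal for the trace form. So $Q(\mathfrak h)\le(b+2)Q(W)$. Hence $Q(\mathfrak s/\mathfrak h)\ge(b-2)Q(W)$. This gives (1), because $b-2\ge b/3$ and $m\le b^2$.

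In the exceptional case, $W=W'\oplus W''$, where $\mathfrak k=\mathfrak{sl}(W')$ acts trivially on $W''$. Both summands are $\mathfrak h$-stable. Put $k''=b-k$, so that $0<k''<k$. Then $m\le b^2-k^2\le2bk''$. The traces of $\mu$ on $W'$ and $W''$ are opposite, so
$$Q(\mathfrak s/\mathfrak h)\ge2\,Q(\operatorname{Hom}(W',W''))\ge2\bigl(k''Q(W')+kQ(W'')\bigr)\ge2k''Q(W).$$
Again (1) follows. ∎

## §6. Proof of Theorem 0.1

A point of degree at most $D$ has all ramification indices at most $D$. So it is enough to prove the second part of the theorem. Take $p$ as in 3.2, and let $\mathcal E$ be the set of exceptional points considered there.

**6.1.** Let $s\in\mathcal E$. Since $p$ is inert in $\mathbf Q(\mu_d)$, the Lie algebra $\mathfrak g_p$ of $G_{\mathbf Q_p}$ is simple over $\mathbf Q_p$. It is a Lie algebra over the field $E=\mathbf Q_p(\zeta+\zeta^{-1})$, where $\zeta$ generates $\mu_d$.

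The Lie algebra of the Galois image lies in $\operatorname{Lie}\hat G$. Its projection to $\mathfrak g_p$ is not surjective, since otherwise its derived algebra would be $\mathfrak g_p$. Choose a maximal proper $\mathbf Q_p$-subalgebra $\mathfrak h_p\subset\mathfrak g_p$ containing this projection.

Since $\mathfrak g_p$ is simple, $\mathfrak h_p$ is self-normalizing, and hence algebraic. A maximal subalgebra of a semisimple Lie algebra in characteristic zero is parabolic or reductive ([Bo75] VIII §10). Let $\mathcal H$ be the normalizer of $\mathfrak h_p$ in $\hat G$. For some finite extension $K$ of $\mathbf Q(s)$, the group $\operatorname{Gal}(\overline K/K)$ acts through $\mathcal H(\mathbf Q_p)$.

**6.2.** The character $\det\mathfrak h_p$ is de Rham, and it is pure of weight $0$. For an embedding $\iota:K\to\overline{\mathbf Q}_p$, let $n_\iota$ be the degree of the Hodge filtration on its de Rham realization. We claim that $\sum_\iota n_\iota=0$.

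By Tate's theorem ([Se68] III), the character is locally algebraic, with exponents $n_\iota$ up to a common sign. Let $q>1$ be an integer congruent to $1$ modulo high powers of $p$ and of the ramified primes. By reciprocity, $q^{\pm\sum n_\iota}$ is a product of values of the character at Frobenius elements. By purity, it has absolute value $1$. This proves the claim.

Choose $\iota$ with $n_\iota\ge0$. It gives a point $s'\in S(\overline{\mathbf Q}_p)$ over $s$, of ramification at most $e$. Let $\mathfrak h\subset\mathfrak g_{s'}$ be the de Rham realization of $\mathfrak h_p$. It is $\Theta_{s'}$-stable by 1.1 (3). By the comparison isomorphism over $B_{\rm dR}$, it is proper, self-normalizing, and parabolic or reductive.

The de Rham realization is a filtered fiber functor on the representations of $\mathcal H$. In characteristic zero, such a filtration is split by a cocharacter of the automorphism group of the functor ([Zi15]). Let $\mu=(\mu_\beta)$ be the component in $\mathfrak g_{s'}$ of the derivative of this cocharacter. Each $\mu_\beta$ splits the Hodge flag of $V_{a(\beta)}$. Since $\mu$ normalizes $\mathfrak h$, we have $\mu\in\mathfrak h$. Moreover,
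$$\operatorname{tr}(\mu\mid\mathfrak g_{s'}/\mathfrak h)=-n_\iota\le0. \tag{1}$$

**6.3.** Let $\mathfrak h_\beta$ be the projection of $\mathfrak h$ to $\mathfrak g_\beta$. The $E$-span of $\mathfrak h_p$ is a subalgebra whose de Rham realization is $\bigoplus\mathfrak h_\beta$. By maximality, this span is $\mathfrak h_p$ or $\mathfrak g_p$.

Suppose that it is $\mathfrak g_p$. Then $\mathfrak h$ is a proper subalgebra which surjects onto every simple factor. By Goursat's lemma, its image in $\mathfrak g_\beta\times\mathfrak g_{\beta'}$ is the graph of an isomorphism for some $\beta\ne\beta'$. Applying powers of $\Theta_{s'}$, we may assume that $\beta=\pm a_0$.

This isomorphism carries $\mu_\beta$ to $\mu_{\beta'}$. It is induced by an isomorphism $V_{a_0}\to V_{a'}$ for one of the two elements $a'$ of $\beta'$. So the Hodge numbers of $V_{a'}$ are a shift of those of $V_{a_0}$, contrary to (H3).

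Hence $\mathfrak h=\bigoplus\mathfrak h_\beta$, and $(\mathfrak h_\beta)$ is a Frobenius system. Its members have a common codimension $m>0$, and they belong to $M_m$.

**6.4.** Let $c_\beta$ be the number of negative eigenvalues of $\mu_\beta$ on $\mathfrak g_\beta/\mathfrak h_\beta$. Then $(\mathfrak h_\beta,F)\in I_\beta(m,c_\beta)$.

The eigenvalues of $\mu$ on $\mathfrak g_{s'}/\mathfrak h$ are integers in $[-w,w]$. By (1) in 6.2, at most $w\sum c_\beta$ of them are positive. Put $\eta_a=1-\max_ih^i_a/b$, so that $\eta_{-a}=\eta_a$. By 5.3,
$$(w+1)\sum_{\beta\in B}c_\beta\ge\frac m{6w^2}\sum_{\beta\in B}\eta_{a(\beta)}=\frac{m}{12w^2}\sum_{a\in A}\eta_a .$$
By (H4) and the inequality $m\ge b-1$, we get
$$\sum_\beta c_\beta\ge m+2n=\dim M_m+2n.$$

There are only finitely many possibilities for $(m,(c_\beta))$. Apply 3.2 to each of them. We find that no component of the closure of $\{s'\mid s\in\mathcal E\}$ is full. Every geometric component of $Z$ is conjugate to one of these components, so it is not full either. By (H1), $Z\ne S$.

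**6.5.** It remains to show that every closed point of $Z$ is exceptional. The isolated points of $Z$ belong to $\mathcal E$.

Let $Y$ be a geometric component of positive dimension. Its monodromy group $G_Y$ is a proper subgroup of $G$ by 6.4, and it is nontrivial by (H2). So its Lie algebra is not an ideal of the simple algebra $\mathfrak g_p$.

Let $s$ be an algebraic point of $Y$, and lift it to the normalization of $Y$. The geometric fundamental group is normal in the arithmetic one. Hence an open subgroup of the Galois image at $s$ normalizes $G_Y$. So this image contains no open subgroup of $G(\mathbf Q_p)$. This completes the proof of Theorem 0.1. ∎

## §7. Proofs of Theorems 0.2 and 0.3

**7.1.** Let $d\ge2r+3$, and let $\mu_d$ act on $x_{r+1}$. For $1\le a\le d-1$, Griffiths' residue calculus ([G69]) identifies $\operatorname{gr}_F^{r-q}V_a$ with the part of degree $(q+1)d-r-1-a$ of the Jacobian ring of $f$. In particular,
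$$b=\frac{(d-1)^{r+1}+(-1)^r}{d},\qquad h^r_a=\binom{d-1-a}{r},\qquad h^0_a=\binom{a-1}{r}.$$

For $a_0=r+1$, both extreme Hodge numbers are nonzero, so no nontrivial shift is possible. Also $h^0_a=1$ only for $a=a_0$. Thus (H3) holds.

By Carlson–Toledo ([CaT99], §2 and its proof for $d$-fold covers with $d$ odd), the monodromy of some $V_a$ over $\mathcal F_{r,d}$ is Zariski dense in its projective unitary group. Conjugating the coefficients, we see that the monodromy group surjects onto $\operatorname{SL}(V_a)$ for every $a$. By Goursat's lemma and 4.1, it is $G$.

The group $\operatorname{GL}_{r+1}$ acts on $\mathcal F_{r,d}$ with finite stabilizers. Choose finitely many smooth connected slices $S$ over $\mathbf Q$ such that the maps $\operatorname{GL}_{r+1}\times S\to\mathcal F_{r,d}$ are étale and jointly surjective. They have dimension
$$n=\binom{d+r}{r}-(r+1)^2.$$
Each slice satisfies (H1). Its period map is an immersion by the infinitesimal Torelli theorem ([G69]). Finite monodromy on a curve would make the period map constant there, so (H2) holds too. Every form becomes equivalent to a point of a slice over an extension of bounded degree.

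**7.2.** *Proof of Theorem 0.2.* Fix $r$ and let $d$ grow. Then $b\sim d^r$ and $n=O(d^r)$, so the right side of (H4) is bounded.

For $d/3\le a\le2d/3$, the number $b-\max_ih^i_a$ is at least $\min(h^r_a,h^0_a)$. This is at least a fixed positive multiple of $d^r$. So the left side of (H4) tends to infinity, and Theorem 0.1 applies to the slices.

Let $Z_D$ be the closure of the set of exceptional points of $\mathcal F_{r,d}$ of degree at most $D$. Étale pull-back commutes with closure. Hence the inverse image of $Z_D$ in $\operatorname{GL}_{r+1}\times S$ is contained in $\operatorname{GL}_{r+1}\times Z$, where $Z$ is given by 0.1 for a larger degree bound. So $Z_D$ is a proper subset, and all its closed points are exceptional. ∎

**7.3.** *Proof of Theorem 0.3.* Let $r=2$ and $d\ge23$. By 7.1, it suffices to treat points $s\in S(\overline{\mathbf Q}_p)$ of bounded ramification on one slice.

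If $X_s$ has Picard number greater than $1$, there is a nonzero algebraic class $v=\sum v_a\in V_s$. By 1.1 (1) and (4), we have $v_a\in F^1$ and $\Theta_sv_a=p\,v_{pa}$. Since $p$ generates $A$, all $v_a$ are nonzero.

Let $\mathfrak m_{\pm a}$ be the line spanned by the traceless part of $v_a\otimes v_{-a}\in\operatorname{End}V_a$. These lines form a Frobenius system. Let $M$ be the set of lines spanned by traceless parts of rank one endomorphisms $x\otimes x'$ of $C^b$. Since $b\ge3$, such a line determines the lines of $x$ and $x'$. So $\dim M=2(b-1)$.

For $a=a(\beta)$, define $I_\beta$ by the conditions $x\in F^1$ and $x'(F^2)=0$. Our system is of type $I$. The fibers of $I_\beta$ have codimension at least $c_\beta=h^0_a+h^2_a$, for the following reasons.

- The condition $x\in F^1$ has codimension $h^0_a$.
- If $x'(F^1)\neq0$, the condition on $F^2$ adds $h^2_a$.
- The alternative $x'(F^1)=0$ adds at least $h^2_a+h^1_a-1$, and $h^1_a\ge b-\binom{d-2}2\ge1$.

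Thus $\sum_\beta c_\beta=\binom{d-1}3$. Since $b-1=(d-1)(d-2)$ and $n=\binom{d+2}2-9$, we have
$$\sum_\beta c_\beta-2n-\dim M=\frac{(d-1)(d-2)(d-15)}6-(d+1)(d+2)+18 .$$
For $d\ge23$, the first term is at least $\frac43(d-1)(d-2)$, which exceeds $(d+1)(d+2)$. So 3.2 applies. Every geometric component of $S$ is full, and the non-density follows.

The case of bounded degree is immediate. Finally, consider number fields of root discriminant at most $R$. Choose finitely many primes $p$ as above with $\prod p^{1/2}>R$. If all primes of a field $K$ over $p$ are ramified, then $p$ contributes at least $p^{1/2}$ to the root discriminant of $K$. So each of our fields has an unramified prime over one of the chosen $p$. We take the union of the finitely many closed subsets obtained for these $p$ with $e=1$. ∎
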